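\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The minimal order of the lattice point remainder for ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Hardy and Nowak, when a smooth oval is dilated about a lattice point, its lattice point remainder gets as large as $\sqrt R(\log R)^{1/4}$. We determine what survives of this when the centre of dilation is arbitrary. The remainder is always $\Omega_-(\sqrt R\log\log R)$, and this is best possible: for almost every centre there is a dense set of $C^\infty$ ovals whose remainder is $O(\sqrt R\log\log R)$.
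\end{abstract}

\subjclass[2020]{Primary 11P21}
\maketitle

\section{Introduction}

This paper concerns the size, as $R\to\infty$, of the remainder
\[
P(R,\alpha):=N(R,\alpha)-\operatorname{area}(K)R^2,
\qquad N(R,\alpha):=\#\big(\Z^2\cap(\alpha+RK)\big).
\]
Here $\alpha\in\R^2$ is a fixed centre and $K$ is an \emph{oval}, that is, a compact convex set which contains the origin in its interior and has a $C^\infty$ boundary of positive curvature. For the unit disc and $\alpha=0$ this is Gauss's circle problem, and Hardy conjectured that in this case
\[
P(R,0)\ll_\epsilon R^{1/2+\epsilon}.
\]
For general ovals, Huxley \cite{Hu} obtained the exponent $131/208+\epsilon$, while work going back to Kendall \cite{Ke} shows that $P(R,\alpha)\ll\sqrt R$ in mean square over $\alpha$. We refer to \cite{IKKN} for a survey.

Hardy \cite{Ha} showed that the $\epsilon$ cannot be dropped from his conjecture. His lower bound for the circle has been refined by powers of $\log\log R$, notably by Soundararajan \cite{So} and Lamzouri \cite{La}, and Nowak extended it to all ovals.

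\begin{thma}[Nowak \cite{No}]
For every oval, $P(R,0)=\Omega_-\big(\sqrt R(\log R)^{1/4}\big)$.
\end{thma}

These results use the fact that all terms in the trigonometric expansion of $P(R,0)$ have the same phase, so that Dirichlet's theorem can align them. This fails once the centre is not a lattice point. For arbitrary centres one has the following distributional result.

\begin{thmb}[Bleher \cite{Bl}]
For every oval and every $\alpha$, the function $P(R,\alpha)/\sqrt R$ is almost periodic in the sense of Besicovitch, and has a limiting distribution of finite variance.
\end{thmb}

For the circle, the tails of this distribution can be studied through the linear independence of square roots \cite{BCDL}. No such independence is available for a general oval, and Theorem B does not rule out that $P(R,\alpha)\ll\sqrt R$. This leaves the question of how small the remainder of an oval can be. We show that the answer is $\sqrt R\log\log R$.

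\begin{Thm}\label{thm:lower}
For every oval $K$ and every $\alpha\in\R^2$ we have
\[
P(R,\alpha)=\Omega_-\big(\sqrt R\log\log R\big).
\]
More precisely, if $t_0>0$ and the curve $-\alpha+t_0\partial K$ contains $\nu\geq1$ lattice points, then
\[
\liminf_{R\to\infty}\frac{P(R,\alpha)}{\sqrt R\log\log R}\leq-\frac{\nu}{2\pi\sqrt{t_0}}.
\]
\end{Thm}

Our main result is the matching upper bound. Write $\|\beta\|$ for the distance from $\beta\in\R^2$ to $\Z^2$.

\begin{Thm}\label{thm:upper}
Let $\alpha\in\R^2$ satisfy
\begin{equation}\label{eq:dioph}
\sum_{h\geq1}h^{-5/4}\|h\alpha\|^{-1/2}<\infty.
\end{equation}
Then every oval can be approximated in the $C^\infty$ topology by ovals $K$ for which
\[
P(R,\alpha)\ll_{K,\alpha}\sqrt R\log\log R\qquad\text{for all real }R\geq4.
\]
\end{Thm}

Condition \eqref{eq:dioph} holds for almost all $\alpha$, as one sees by integrating, and also for explicit centres such as $(\sqrt2,0)$. Thus Theorem A fails for almost every centre, even if $1/4$ is replaced by any other positive exponent. In particular, the ovals of Theorem \ref{thm:upper} obey the bound that Hardy conjectured for the circle. The construction is probabilistic, and it says nothing about analytic ovals or rational centres.

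To prove Theorem \ref{thm:lower}, we evaluate the trigonometric expansion of $P$ at a \emph{negative} radius. There it becomes the conjugate series of a function with a jump, so it diverges logarithmically, as in Luk\'acs's theorem \cite[Chapter II]{Zy}. Jurkat \cite{Ju} used values outside the arithmetic range in a similar way for the Mertens function. Dirichlet's theorem moves the large partial sum to a large positive radius, and a nonnegative kernel of Fej\'er type transfers it to the full series. This last device is classical; see Ingham \cite{In}, and \cite[Lemma 2.2]{GL} for its use with character sums.

For Theorem \ref{thm:upper}, we perturb the oval so that the frequencies of its primitive lattice vectors of length about $T$ become rational, with common denominator about $2^{\sqrt T}$. Each dyadic block of the expansion is then periodic in $R$, and randomness keeps it bounded over a whole period. For a given $R$, all but the first $O(\log\log R)$ blocks turn out to be negligible.

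\section{The key lemmas}

We write $e(x)=e^{2\pi ix}$, and call the numbers $1,2,4,\dots$ \emph{dyadic}. Let $H(\xi)=\max_{y\in K}\xi\cdot y$ be the support function of $K$. Let $\rho(\xi)$ be the radius of curvature of $\partial K$ at the point with outer normal $\xi/|\xi|$, and put
\[
a(\xi)=\rho(\xi)^{1/2}|\xi|^{-3/2},\qquad E(t,\beta)=t^{-1/2}P(t,\beta).
\]
On the unit circle, $\rho=H+H''$. Hence any smooth function that is homogeneous of degree one, and close enough to $H$ in $C^2$ on the circle, is again the support function of an oval. The letter $m$ always denotes a nonzero lattice vector. Implied constants may depend on $K$.

Our first lemma is the standard expansion of the remainder.

\begin{lem}\label{lem:poisson}
There is a function $E_0(t,\beta)$, continuous for $t>0$ and $O(1/t)$ uniformly in $\beta$, such that for every $\phi\in C_c^\infty(0,\infty)$,
\[
\int(\pi E+E_0)(t,\beta)\phi(t)\,dt
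=\sum_m a(m)\int\Re\big(e(tH(m)+m\cdot\beta-\tfrac38)\big)\phi(t)\,dt.
\]
\end{lem}

\begin{proof}
The function $y\mapsto\int\phi(t)t^{-1/2}1_{tK}(y-\beta)\,dt$ is smooth and compactly supported. We apply Poisson summation to it and insert the asymptotic formula \cite{He}
\[
\int_Ke(\xi\cdot y)\,dy=\frac{a(\xi)e(H(\xi)-\frac38)+a(-\xi)e(\frac38-H(-\xi))}{2\pi}+O(|\xi|^{-5/2})
\]
with $\xi=tm$. The error terms form a series of continuous functions of $t$ which is dominated by $O(t^{-1}\sum_m|m|^{-5/2})$.
\end{proof}

Next we bound the sums
\[
F(U;t,\beta):=\sum_{U\leq|m|<2U}a(m)e(tH(m)+m\cdot\beta)
\]
when $t$ is small compared with $U^2$. The trivial bound is $O(U^{1/2})$.

\begin{lem}\label{lem:shell}
Let $\beta\notin\Z^2$ and $V\geq1$. Suppose that for both signs and all $s\geq4$,
\begin{equation}\label{eq:annulus}
N(s+s^{-1/2},\pm\beta)-N(s-s^{-1/2},\pm\beta)\leq V\sqrt s.
\end{equation}
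Then $F(U;t,\beta)\ll V+\|\beta\|^{-1/2}$ whenever $U\geq1$ and $|t|\leq U^{1.9}$.
\end{lem}

\begin{proof}
By complex conjugation we may assume that $t\geq0$. The terms with $|m|$ within $O(\sqrt U)$ of $U$ or $2U$ contribute $O(1)$. Outside these two ranges, the indicator function of $[U,2U)$ is a sum of smooth functions $\psi$. There are $O(1)$ of them for each dyadic $L\in[\sqrt U,U]$, each supported in a subinterval of $[U,2U]$ of length $O(L)$ and satisfying $\psi^{(i)}\ll_iL^{-i}$. By Poisson summation, such a function contributes $\sum_{n\in\Z^2}\mathcal I(n-\beta)$, where
\[
\mathcal I(y)=\int_0^\infty\!\!\int_{|\theta|=1}\psi(r)r^{-1/2}\rho(\theta)^{1/2}e(r\phi(\theta))\,d\theta\,dr,
\qquad\phi(\theta)=tH(\theta)-y\cdot\theta.
\]
Put $\Delta=t+|y|$ and $d=\operatorname{dist}(y,t\partial K)$. If $x(\theta)\in\partial K$ has outer normal $\theta$, then
\[
\phi^2+\phi'^2=|tx(\theta)-y|^2,\qquad\phi+\phi''=t\rho.
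\]
Where $|tx(\theta)-y|\gg\Delta$, one of $|\phi|,|\phi'|$ is $\gg\Delta$. Using a smooth partition of unity and integrating by parts in $r$ or in $\theta$, we find that these $\theta$ contribute
\begin{equation}\label{eq:far}
\ll LU^{-1/2}(1+L\Delta)^{-3}.
\end{equation}
This covers all $\theta$ unless $d<c\Delta$, where $c>0$ is a small constant.

Suppose that $d<c\Delta$. Then $t\asymp\Delta$, and there remains a short arc around the normal $\theta_0$ at the point of $t\partial K$ nearest to $y$. We have $\phi'(\theta_0)=0$ and $|\phi(\theta_0)|=d$, and $\phi''\asymp t$ on the arc. By stationary phase, the integral over the arc equals $e(r\phi(\theta_0))b(r)$ with $b^{(i)}(r)\ll_i(rt)^{-1/2}r^{-i}$. Integrating by parts in $r$, we see that the arc contributes
\begin{equation}\label{eq:near}
\ll LU^{-1}\Delta^{-1/2}(1+Ld)^{-3}.
\end{equation}

The sum of \eqref{eq:far} over $y=n-\beta$ is $\ll(L/U)^{1/2}\|\beta\|^{-1/2}$. If $t\leq8$, then \eqref{eq:near} occurs for $O(1)$ values of $n$, and its sum obeys the same bound. If $t>8$, then by \eqref{eq:annulus} there are $O(V(\sqrt t+\kappa t))$ relevant $n$ with $d\leq\kappa$, so the sum of \eqref{eq:near} is $\ll V(L+\sqrt t)/U$. Summing over $L$ gives the lemma, since $\sqrt t\log(2U)\ll U$.
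\end{proof}

The last lemma is a tail estimate for an exponential sum with a random phase. Its proof begins with the broad--narrow dichotomy of Bourgain and Guth \cite{BG}. From now on,
\[
\delta:=1/1000.
\]

\begin{lem}\label{lem:tail}
Let $A\geq2$ and $D=2\lceil A/\delta\rceil$. Let $x_0\in[-2,2]$, and let $f$ be a real function on $[-2,2]$ with $f\geq1/C_0$ and $\|f\|_{C^{1001}}\leq C_0$. Suppose that $U$ is large in terms of $A$ and $C_0$, and that $U^{1.8}\leq Y\leq U^A$. Given coefficients $|b(q,p)|\leq1$, put
\[
S=\sum_{U/2\leq q\leq2U}\ \sum_{|p|\leq q}b(q,p)\,
e\bigg(\tau qf\Big(\frac pq\Big)+q\sum_{\ell=1}^D\eta_\ell\Big(\frac pq-x_0\Big)^\ell\bigg).
\]
If $(\tau,\eta)$ is uniformly distributed in $[-2,2]\times[-Y,Y]^D$, then for all $V\geq1$,
\[
\mathbb P\big(|S|\geq VU^{3/2-2\delta}\big)\ll_{A,C_0}V^{-6}Y^{-1.01}U^{-1.03}.
\]
\end{lem}

\begin{proof}
For a half-open interval $I$, let $S_I$ be the part of $S$ with $p/q\in I$. It has $O(U^2|I|+U)$ terms.

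\emph{Finding many large subsums.} Suppose that $|S|\geq VU^{3/2-2\delta}$. Cover $[-1,1]$ by consecutive intervals of length $U^{-\delta}$. One of them, say $I$, has $|S_I|\gg VU^{3/2-3\delta}$. Split $I$ into $B=(2D)^{1000}$ equal parts, and call a part $J$ significant if $|S_J|\geq|S_I|/(2B)$. If at least $D$ parts are significant, we stop. Otherwise some part has $|S_J|\geq|S_I|/(2D)=B^{-\delta}|S_I|$, and we repeat the procedure with $J$ in place of $I$.

An interval $I$ of length $w$ reached in this way satisfies $|S_I|\gg VU^{3/2-3\delta}w^\delta$. This contradicts the trivial bound the first time that $w<U^{-0.51}$. So we stop at a length
\[
w=U^{-\gamma},\qquad\delta\leq\gamma\leq0.51,
\]
and $I$ then has $D/2$ pairwise nonadjacent parts $J$ with $|S_J|\gg VU^{3/2-4\delta}$.

Write $Y=U^r$, and let $s$ be the least integer with $(2s-1)\gamma\geq r$. Then $3\leq s\leq D/2$ and
\[
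(2s-1)\gamma=r+u\gamma\quad\text{with }0\leq u<2.
\]
Put $Z=1/(Yw^{2s-1})=w^{-u}$. We claim that for any fixed $I$ of length $w$, and any pairwise nonadjacent parts $J_1,\dots,J_s$ of $I$, listed from left to right,
\begin{equation}\label{eq:moment}
\mathbb E\prod_{i=1}^s|S_{J_i}|^2\ll(U^2w)^sZ(1+Zw).
\end{equation}

\emph{Proof of \eqref{eq:moment}.} For points $(q_i,p_i)$ and $(q_i',p_i')$ with slopes $x_i=p_i/q_i$ and $x_i'=p_i'/q_i'$ in $J_i$, define
\[
\Lambda(\phi)=\sum_{i=1}^s\big(q_i\phi(x_i)-q_i'\phi(x_i')\big).
\]
We majorize the density of $(\tau,\eta)$ by a product of Fej\'er kernels. This bounds the left side of \eqref{eq:moment} by a constant times the number of solutions of
\begin{equation}\label{eq:system}
|\Lambda(f)|\leq1,\qquad|\Lambda((x-x_0)^\ell)|\leq1/Y\quad(1\leq\ell\leq D).
\end{equation}
Fix the points $(q_i,p_i)$, for which there are $O((U^2w)^s)$ choices.

Write $f(x)=f(x_0)+(x-x_0)g(x)$. On $I$, the function $g$ differs by $O(w^{1000})=O(1/U)$ from a polynomial of degree at most $999$ with bounded coefficients. Hence \eqref{eq:system} implies $\Lambda(1)\ll1$. At the cost of a bounded factor, we may therefore fix the integer $\sum_iq_i'$.

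Now take two solutions $(q_i',p_i')_i$ and $(q_i'',p_i'')_i$. Map $I$ affinely onto $[0,1)$, and let $v_i',v_i''$ be the images of their slopes. Subtracting the two systems \eqref{eq:system}, and using $\sum q_i'=\sum q_i''$, we obtain
\begin{equation}\label{eq:interp}
\sum_{i=1}^s\Big((q_i'-q_i'')\phi(v_i')+q_i''(v_i'-v_i'')\phi[v_i',v_i'']\Big)\ll\frac1{Yw^n}
\end{equation}
for every polynomial $\phi$ with bounded coefficients and degree at most $n\leq2s-1$. Here $\phi[v',v'']$ is the divided difference, read as a derivative if $v'=v''$.

Put $\mathcal Z_0=\emptyset$, $\mathcal Z_1=\{1\}$ and $\mathcal Z_2=\{1,s\}$. For $j=0,1,2$, the $2s-j$ functionals
\[
\phi(v_i')\quad(i\notin\mathcal Z_j),\qquad\phi[v_i',v_i'']\quad(1\leq i\leq s)
\]
are linearly independent on the real polynomials of degree at most $2s-1-j$. Indeed, if they all vanish at $\phi$, then $\phi$ has $2(s-j)$ zeros, counted with multiplicity. So $\phi'$ has $2(s-j)-1$ zeros in their convex hull. It has one more zero outside this hull for each $i\in\mathcal Z_j$. This makes $2s-1-j$ zeros of $\phi'$ in all, which forces $\phi=0$.

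The images of the closures of the $J_i$ are disjoint, and they form one of boundedly many configurations. By compactness, the interpolation problems above have uniformly bounded inverses. Thus if $q_i'=q_i''$ for $i\in\mathcal Z_j$, then \eqref{eq:interp} with $n=2s-1-j$ yields
\[
|q_i'-q_i''|+|p_i'-p_i''|\ll|q_i'-q_i''|+U|v_i'-v_i''|\ll Zw^j\qquad(1\leq i\leq s).
\]
Taking $j=0,1,2$ in turn, we find $O(Z)$ choices for $q_1'$, then $O(1+Zw)$ choices for $q_s'$, and then $O(1)$ choices for the remaining variables, because $Zw^2\leq1$. This proves \eqref{eq:moment}.

\emph{Conclusion.} For a given $w$ there are $O(1/w)$ choices of $I,J_1,\dots,J_s$. By \eqref{eq:moment} and Markov's inequality, the probability that we stop at length $w$ is $\ll V^{-2s}U^{-\Gamma}$, where
\begin{align*}
\Gamma&=(1+\gamma-8\delta)s-\gamma-u\gamma-\gamma\max(u-1,0)\\
&=\frac{1+\gamma-8\delta}{2\gamma}\,r+\Big((1-\gamma-8\delta)\frac{1+u}2-\gamma\max(u-1,0)\Big).
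\end{align*}
Since $\gamma\leq0.51$, the coefficient of $r$ is at least $1.47$. The last bracket is concave in $u$, and it is at least $0.21$ at $u=0$ and at $u=2$. As $r\geq1.8$, we get
\[
\Gamma\geq1.47r+0.21\geq1.01r+1.038.
\]
It remains to sum over the $O(\log U)$ possible values of $w$.
\end{proof}

\section{Proof of Theorem 1}

A suitable $t_0$ exists, since every lattice point other than $-\alpha$ lies on one of the curves $-\alpha+t\partial K$. Fix a smooth function $0\leq\chi\leq1$ which is supported in $[-t_0/2,t_0/2]$ and equals $1$ near $0$. Write
\[
z_m(t,\beta)=a(m)e(tH(m)+m\cdot\beta-\tfrac38).
\]

Let $k$ be a Schwartz function, let $\check k(\xi)=\int k(u)e(\xi u)\,du$, and let $L\geq1$. The Fourier transform of $(1-\chi(u))Lk(Lu)$ is $O(L^{-1}(1+|\xi|)^{-1})$. Hence Lemma \ref{lem:poisson} gives, for $t\geq t_0$,
\begin{multline}\label{eq:kernel}
\int(\pi E+E_0)(t+u,\beta)\chi(u)Lk(Lu)\,du\\
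=\frac12\sum_m\bigg(\check k\Big(\frac{H(m)}L\Big)z_m(t,\beta)+\check k\Big(-\frac{H(m)}L\Big)\overline{z_m(t,\beta)}\bigg)+O(1/L).
\end{multline}
This is uniform in $t$, and for $k$ in a bounded set of Schwartz functions.

We first take $t=t_0$ and $\beta=-\alpha$, and let $\check k=\psi$ be real and supported in $[1/2,2]$. Near $t_0$, the function $(\pi E+E_0)(t,-\alpha)$ is continuous except for an upward jump of size $\pi\nu/\sqrt{t_0}$ at $t_0$. We have $\int k=0$ and
\[
\int_0^\infty k(u)\,du=\frac1{2\pi i}\int\psi(\xi)\frac{d\xi}\xi.
\]
Therefore, as $L\to\infty$,
\begin{equation}\label{eq:jump}
\Im\sum_m\psi\Big(\frac{H(m)}L\Big)z_m(t_0,-\alpha)
=-\frac{\nu}{\sqrt{t_0}}\int\psi(\xi)\frac{d\xi}\xi+o(1),
\end{equation}
uniformly for $\psi$ in a bounded set of such functions.

Next fix an even Schwartz function $k\geq0$ such that $\omega=\check k$ is supported in $[-1,1]$ and $\omega(0)=1$. For large dyadic $T$ and all real $t$, put
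\[
G_T(t)=\Re\sum_m\omega\Big(\frac{H(m)}T\Big)z_m(t,\alpha).
\]
The key identity is $\overline{z_m(-t_0,\alpha)}=-iz_m(t_0,-\alpha)$, which shows that
\[
G_T(-t_0)=\Im\sum_m\omega\Big(\frac{H(m)}T\Big)z_m(t_0,-\alpha).
\]
We insert a smooth dyadic partition of unity in $H(m)$ and apply \eqref{eq:jump} to each of the $O(\log T)$ pieces. Since $\int_1^\infty\omega(\xi/T)\,d\xi/\xi=\log T+O(1)$, this gives
\[
G_T(-t_0)=-\Big(\frac\nu{\sqrt{t_0}}+o(1)\Big)\log T.
\]

The sum $G_T$ has $O(T^2)$ terms. By Dirichlet's theorem, there is an integer $1\leq j\leq T^{O(T^2)}$ such that $jTH(m)$ lies within $1/T$ of an integer for all of them. Put $R=jT-t_0$. Then $R\to\infty$ with $T$, and
\[
G_T(R)=G_T(-t_0)+O(T^{-1/2}),\qquad\log\log R\leq(2+o(1))\log T.
\]
Finally, apply \eqref{eq:kernel} with $t=R$, $\beta=\alpha$ and $L=T$. The right side is $G_T(R)+O(1/T)$. The weight on the left is nonnegative and has total mass $1+o(1)$. Hence there is an $R'$ with $|R'-R|\leq t_0/2$ and
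\[
\pi E(R',\alpha)\leq-\Big(\frac\nu{\sqrt{t_0}}+o(1)\Big)\log T,
\]
and the theorem follows. \qed

\section{Construction of the oval}

For dyadic $T$, let $\PP_T$ be the set of primitive lattice vectors with $T\leq|m|<2T$, and let
\[
M_T=2^{\lceil\sqrt T\rceil}.
\]

\begin{prop}\label{prop:oval}
Let $\alpha\in\R^2$. Arbitrarily $C^\infty$-close to any given oval, there is an oval $K$ with the following properties. Here $T$ is dyadic and $h$ is any nonzero integer.
\begin{enumerate}
\item[(i)] If $T$ is large, then $M_TH(m)\in\Z$ for all $m\in\PP_T$.
\item[(ii)] If $T^{1.9}\leq|t|\leq M_T/2$ and $w$ is smooth on $\{1/2\leq|x|\leq3\}$, then
\[
\sum_{m\in\PP_T}a(m)w(m/T)e(tH(m)+hm\cdot\alpha)\ll|h|^{1/5}T^{-\delta}\|w\|_{C^{1000}}.
\]
\item[(iii)] If $U=T/j$ for an integer $1\leq j\leq T$, and $U^{1.9}\leq|t|\leq U^5$, then $F(U;t,jh\alpha)\ll|jh|^{1/5}$.
\end{enumerate}
\end{prop}

Let $H_0$ be the support function of the given oval. We add to it perturbations that are homogeneous of degree one, and we measure their norms on the unit circle. The construction involves a large number $T_0$ and a function $A(T)\geq1$ tending to infinity, both to be chosen later. All the random variables $\xi$ and $k$ below are independent.

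\emph{The first perturbation.} For dyadic $X\geq T_0$, let $Q=\lceil40(\log X)^2\rceil$, and split $[-1,1]$ into intervals $I$ of length $1/(10Q^2)$. The concentric interval $3I$ contains at most one fraction with denominator at most $Q$. Let $x_I$ be this fraction if it exists, and the midpoint of $I$ otherwise. Let $\chi_I$ be a rescaled copy of a fixed bump function, equal to $1$ on $I$ and supported in $3I$. With $\xi_{X,I,\ell}$ uniform on $[-1,1]$, consider the function
\[
(q,p)\longmapsto X^{-\delta}q\sum_I\chi_I(p/q)\sum_{\ell\geq1}\xi_{X,I,\ell}(p/q-x_I)^\ell
\]
for $q>0$, extended by zero to $q\leq0$. Let $\Psi_X$ be the sum of four independent copies of it, rotated through the multiples of $\pi/2$. Then
\[
\|\Psi_X\|_{C^n}\ll_nX^{-\delta}(\log X)^{4n}.
\]
Also, $\Psi_X(m)=0$ for all lattice vectors with $|m|\leq Q$. In particular,
\begin{equation}\label{eq:frozen}
\Psi_X(m)=0\qquad\text{if }m\in\PP_T\text{ and }M_T\leq X^3.
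\end{equation}

\emph{The second perturbation.} For $m\in\PP_T$, let $\Phi_m(x)$ be $|x|/|m|$ times a bump function of $\arg x$ with values in $[0,1]$. We take the bump to equal $1$ at $\arg m$ and to be supported within $1/(100T^2)$ of it. For fixed $T$, the functions $\Phi_m$ have disjoint supports on the circle, and $\|\Phi_m\|_{C^n}\ll_nT^{2n}$. Moreover $\Phi_m(m)=1$, while $\Phi_m$ vanishes at every other primitive vector of length less than $2T$.

Let $k_m$ be uniform on $\{0,1,\dots,L_T-1\}$, where $L_T=\lceil M_TT^{-A(T)}\rceil$. We define
\begin{equation}\label{eq:H}
H=H_0+\sum_{X\geq T_0}\Psi_X+\sum_{T\geq T_0}\sum_{m\in\PP_T}\frac{k_m+\kappa_m}{M_T}\,\Phi_m.
\end{equation}
The corrections $\kappa_m\in[0,1)$ are chosen recursively in $T$ so that $M_TH(m)\in\Z$ for $m\in\PP_T$. This is possible because later terms of the double sum do not change $H(m)$. Thus (i) holds. For $m\in\PP_T$, the correction $\kappa_m$ depends only on the variables $k$ belonging to smaller $T$, and on the values of the functions $\Psi_X$ at primitive vectors of length less than $2T$.

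The series \eqref{eq:H} converges in every $C^n$, uniformly in all the choices. By taking $T_0$ large after $A(\cdot)$ has been fixed, we can make the sum of the $C^n$ norms of its dyadic blocks as small as we please, for any given $n\geq1001$. Hence $H$ is the support function of an oval as close to the given one as required.

For a fixed set $\mathcal A$ of lattice vectors in the shell $U\leq|m|<2U$, put
\[
S_{\mathcal A}(t,\beta)=\sum_{m\in\mathcal A}e(tH(m)+m\cdot\beta).
\]

\begin{lem}\label{lem:moderate}
Let $A\geq2$, $U\geq T_0$, $V\geq1$ and $\beta\in\R^2$. Then
\[
\mathbb P\Big(\max_{U^{1.9}\leq t\leq U^A}|S_{\mathcal A}(t,\beta)|>VU^{3/2-\delta}\Big)\leq C(A)V^{-6}U^{-0.02},
\]
where $C(A)$ depends only on $A$ and $H_0$.
\end{lem}

\begin{proof}
In this proof, implied constants depend only on $A$ and $H_0$. By the trivial bound, we may assume that $U$ is large in terms of these. Fix a dyadic $X\in[U^{1.9}/2,U^A]$ and an integer $t_1\in[X,2X)$, and consider $t\in[t_1,t_1+1]$.

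Let $H^\flat$ be obtained from \eqref{eq:H} by deleting the corrections $\kappa_m$ for which $M_T>X^3$. Then $H(m)-H^\flat(m)\ll|m|X^{-3}$, so replacing $H$ by $H^\flat$ changes $S_{\mathcal A}(t,\beta)$ by $O(U^3X^{-2})=O(1)$. By \eqref{eq:frozen}, the remaining corrections do not depend on $\Psi_X$.

We split $\mathcal A$ into $O((\log X)^4)$ sectors, according to the four rotations and the intervals $I$ in the definition of $\Psi_X$. Let $S(t)$ be the sum, formed with $H^\flat$, over one sector. After a rotation, its points are $m=(q,p)$ with $|p|\leq q$ and $p/q\in I$. Take $D$ as in Lemma \ref{lem:tail}, and condition on all the variables except $\xi_\ell=\xi_{X,I,\ell}$ for $1\leq\ell\leq D$. In this sector,
\[
H^\flat(q,p)=qf(p/q)+X^{-\delta}q\sum_{\ell=1}^D\xi_\ell(p/q-x_I)^\ell,
\]
where $f(x)$ is the value of $H^\flat(1,x)$ when $\xi_1=\dots=\xi_D=0$. The function $f$ is now fixed, and it satisfies the hypotheses of Lemma \ref{lem:tail} with $C_0$ depending only on $H_0$.

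Let $\tau$ be uniform on $[-2,2]$, and put $\eta_\ell=(t_1+\tau)X^{-\delta}\xi_\ell$ and $Y=3X^{1-\delta}$. Then $U^{1.8}\leq Y\leq U^A$, and the law of $(\tau,\eta)$ is at most a constant times the uniform law on $[-2,2]\times[-Y,Y]^D$. Moreover, $S(t_1+\tau)$ has the form considered in Lemma \ref{lem:tail}, with $b(m)=e(t_1qf(p/q)+m\cdot\beta)$ on the sector. Put $\Theta=U^{3/2-2\delta}$. Integrating the tail bound, and using $Y^{1.01}\geq X$, we get
\[
\mathbb E\,\mathcal J\ll\Theta V^{-5}X^{-1}U^{-1.03},
\qquad\text{where }\ \mathcal J=\int_{-2}^2\max\big(|S(t_1+\tau)|-V\Theta,0\big)\,d\tau.
\]

The frequencies of $S$ are $O(U)$, so $S(t)=\int S(t+u)U\varphi(Uu)\,du$ for a fixed Schwartz function $\varphi$. The range $|u|>1$ contributes $O(1)$, and hence
\[
\max_{t_1\leq t\leq t_1+1}|S(t)|\ll V\Theta+U\mathcal J.
\]
By Markov's inequality, this is $O(V\Theta)$ outside an event of probability $O(V^{-6}X^{-1}U^{-0.03})$. We now sum over $t_1$, the sectors and $X$. The lemma follows, since $(\log X)^4\Theta=o(U^{3/2-\delta})$.
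\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:oval}]
Choose $A(T)$ tending to infinity so slowly that $C(A(T)+1)\leq T^{0.01}$ for all large $T$, and then choose $T_0$. We claim that almost surely the following bounds hold, with implied constants depending on the outcome:
\begin{align}
S_{\PP_T}\Big(t,h\alpha+\frac n{8T}\Big)&\ll|h|^{1/5}T^{3/2-\delta}
&&(T^{1.9}\leq t\leq M_T/2),\label{eq:S1}\\
S_{\mathcal A_U}\Big(t,jh\alpha+\frac n{8U}\Big)&\ll|jh|^{1/5}U^{3/2-\delta}
&&(U^{1.9}\leq t\leq U^5).\label{eq:S2}
\end{align}
Here $U=T/j$, and $\mathcal A_U$ is the full shell $U\leq|m|<2U$. The vector $n\in\Z^2$ satisfies $|n|\leq T^\delta$ in \eqref{eq:S1} and $|n|\leq U^\delta$ in \eqref{eq:S2}. The two bounds are trivial for $T<T_0$ and $U<T_0$ respectively.

For \eqref{eq:S2}, apply Lemma \ref{lem:moderate} with $A=5$ and $V=|jh|^{1/5}$. The probabilities of failure sum to
\[
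\ll\sum_{j\geq1}\sum_{h\neq0}|jh|^{-6/5}\sum_{T\geq j}(T/j)^{2\delta-0.02}<\infty.
\]
By the Borel--Cantelli lemma there are almost surely only finitely many failures, and these can be absorbed into the implied constant. The same argument, with $A=A(T)+1$ and $V=|h|^{1/5}$, proves \eqref{eq:S1} for $t\leq T^{A(T)+1}$.

Now let $T^{A(T)+1}\leq t\leq M_T/2$. Condition on all the $\Psi_X$ and on the variables $k$ belonging to smaller $T$. Then $H(m)-k_m/M_T$ is fixed for $m\in\PP_T$, so the terms of $S_{\PP_T}(t,\beta)$ are independent. The modulus of the mean of each term is
\[
\big|\mathbb E\,e(tk_m/M_T)\big|\leq\frac{M_T}{2L_Tt}\leq\frac1T.
\]
By Hoeffding's inequality, for large $T$ we have $|S_{\PP_T}(t,\beta)|\leq T^{1.4}$ outside an event of probability $O(\exp(-cT^{0.8}))$, where $c>0$ is absolute. We apply this on a $T^{-3}$-net of pairs $(t,\beta)$ with $\beta\in\R^2/\Z^2$. The net has $O(M_TT^9)=\exp(O(\sqrt T))$ points, and the first derivatives of $S_{\PP_T}$ are $O(T^3)$. A further application of the Borel--Cantelli lemma completes the proof of \eqref{eq:S1}.

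Fix an outcome for which \eqref{eq:S1} and \eqref{eq:S2} hold. By conjugation, they also hold with $-t$ in place of $t$. To obtain (ii), write $a(m)=T^{-3/2}a(m/T)$. Multiply $a(x)w(x)$ by a smooth cutoff which equals $1$ for $1\leq|x|\leq2$ and is supported in $1/2<|x|<3$. Expand the result as a Fourier series $\sum_nc_ne(n\cdot x/8)$, so that
\[
c_n\ll\|w\|_{C^{1000}}(1+|n|)^{-1000}.
\]
We use \eqref{eq:S1} for $|n|\leq T^\delta$ and the trivial bound for the other $n$. Property (iii) follows from \eqref{eq:S2} in the same way.
\end{proof}

\section{Proof of Theorem 2}

Let $K$ be an oval supplied by Proposition \ref{prop:oval}. Implied constants may now depend on $K$ and $\alpha$. Put
\[
F_T^*(t,\beta)=\sum_{m\in\PP_T}a(m)e(tH(m)+m\cdot\beta).
\]
We first show that only the blocks with $T\ll(\log t)^2$ affect the remainder.

\begin{lem}\label{lem:short}
Let $t\geq4$ and $|s-t|\leq t^{-1/2}$, and let $h$ be a nonzero integer. Then
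\[
\pi E(s,h\alpha)=\Re\bigg(e(-\tfrac38)\sum_{T:\,M_T<t^3}\ \sum_{j\geq1}j^{-3/2}F_T^*(jt,jh\alpha)\bigg)+O(|h|^{1/5}).
\]
\end{lem}

\begin{proof}
Fix a smooth function $k\geq0$ supported in $[1,2]$ with $\int k=1$. The function $N(\cdot,\beta)$ is nondecreasing, and it is $O(t^2)$ near $t$. Hence $E(s_2,\beta)\geq E(s_1,\beta)-O(1)$ whenever $t-2t^{-1/2}\leq s_1\leq s_2\leq t+2t^{-1/2}$. So, up to $O(1)$, the value $E(s,h\alpha)$ lies between the two averages
\[
\int E(t\pm ut^{-1/2},h\alpha)k(u)\,du.
\]
By Lemma \ref{lem:poisson}, $\pi$ times such an average equals $\Re(e(-\frac38)\Sigma)+O(1)$, where
\[
\Sigma=\sum_T\sum_{j\geq1}j^{-3/2}\sum_{m\in\PP_T}a(m)W\Big(\frac{jH(m)}{\sqrt t}\Big)e(jtH(m)+jhm\cdot\alpha).
\]
Here $W(x)=\int k(u)e(\pm ux)\,du$ is a Schwartz function with $W(0)=1$, and we have written each lattice vector as a positive multiple of a primitive one.

If $M_T<t^3$, then $T\ll(\log t)^2$, and replacing $W$ by $1$ costs
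\[
\ll T^{1/2}\sum_jj^{-3/2}\min(1,jT/\sqrt t)\ll Tt^{-1/4}.
\]
These errors sum to $O(1)$.

Consider next the terms with $M_T\geq t^3$. Those with $jT>t^{0.51}$ contribute $O(1)$, by the rapid decay of $W$. For the others we have $T^{1.9}\leq jt\leq M_T/2$. The functions $w(x)=W(jTH(x)/\sqrt t)$ have uniformly bounded $C^{1000}$ norms on $1/2\leq|x|\leq3$. By Proposition \ref{prop:oval}(ii), these terms therefore contribute
\[
\ll\sum_T\sum_jj^{-3/2}|jh|^{1/5}T^{-\delta}\ll|h|^{1/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The main term in Lemma \ref{lem:short} does not depend on $s$. Subtracting the cases $s=t\pm t^{-1/2}$, we find that
\[
N(t+t^{-1/2},h\alpha)-N(t-t^{-1/2},h\alpha)\ll|h|^{1/5}\sqrt t
\]
for all $t\geq4$ and $h\neq0$. Thus Lemma \ref{lem:shell} applies to every nonzero multiple of $\alpha$. Put
\[
\mathcal B(n)=n^{1/5}+\|n\alpha\|^{-1/2}.
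\]
Combining Lemma \ref{lem:shell} with Proposition \ref{prop:oval}(iii), we obtain
\begin{equation}\label{eq:full}
F(T/j;t,jh\alpha)\ll\mathcal B(jh)\qquad\big(h\geq1,\ 1\leq j\leq T,\ |t|\leq(T/j)^5\big).
\end{equation}

We claim that for every dyadic $T$, every $h\geq1$ and \emph{every} real $t$,
\begin{equation}\label{eq:block}
F_T^*(t,h\alpha)\ll\sum_{j\geq1}j^{-3/2}\mathcal B(jh).
\end{equation}
This is trivial for bounded $T$. For large $T$, the left side has period $M_T$ in $t$ by Proposition \ref{prop:oval}(i), so we may assume that $|t|\leq M_T/2$. If $|t|\geq T^{1.9}$, then \eqref{eq:block} follows from Proposition \ref{prop:oval}(ii). If $|t|<T^{1.9}$, we use M\"obius inversion:
\[
F_T^*(t,h\alpha)=\sum_{j\geq1}\mu(j)j^{-3/2}F(T/j;jt,jh\alpha).
\]
By the trivial bound, the terms with $j>\sqrt T$ contribute $\ll\sqrt T\sum_{j>\sqrt T}j^{-2}\ll1$. For $j\leq\sqrt T$ we have $|jt|\leq T^{2.4}\leq(T/j)^5$, so \eqref{eq:full} applies. This proves \eqref{eq:block}.

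Let $d(n)$ denote the divisor function. From \eqref{eq:block} and \eqref{eq:dioph} we deduce that
\[
\sum_{h\geq1}h^{-3/2}|F_T^*(hR,h\alpha)|\ll\sum_{n\geq1}\frac{d(n)}{n^{3/2}}\Big(n^{1/5}+\|n\alpha\|^{-1/2}\Big)\ll1,
\]
uniformly in $T$ and $R$. There are $O(\log\log R)$ dyadic $T$ with $M_T<R^3$. Lemma \ref{lem:short}, with $s=t=R$ and $h=1$, therefore gives $E(R,\alpha)\ll\log\log R$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} P. M. Bleher, \emph{On the distribution of the number of lattice points inside a family of convex ovals}, Duke Math. J. 67 (1992), 461--481.

\bibitem{BCDL} P. M. Bleher, Z. Cheng, F. J. Dyson and J. L. Lebowitz, \emph{Distribution of the error term for the number of lattice points inside a shifted circle}, Comm. Math. Phys. 154 (1993), 433--469.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

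\bibitem{GL} L. Goldmakher and Y. Lamzouri, \emph{Lower bounds on odd order character sums}, Int. Math. Res. Not. (2012), no. 21, 5006--5013.

\bibitem{Ha} G. H. Hardy, \emph{On Dirichlet's divisor problem}, Proc. London Math. Soc. (2) 15 (1916), 1--25.

\bibitem{He} C. S. Herz, \emph{Fourier transforms related to convex sets}, Ann. of Math. (2) 75 (1962), 81--92.

\bibitem{Hu} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) 87 (2003), 591--609.

\bibitem{In} A. E. Ingham, \emph{A note on the distribution of primes}, Acta Arith. 1 (1936), 201--211.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{Ju} W. B. Jurkat, \emph{On the Mertens conjecture and related general $\Omega$-theorems}, Proc. Sympos. Pure Math. 24, Amer. Math. Soc., 1973, 147--158.

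\bibitem{Ke} D. G. Kendall, \emph{On the number of lattice points inside a random oval}, Quart. J. Math. Oxford 19 (1948), 1--26.

\bibitem{La} Y. Lamzouri, \emph{Sharp omega results for the divisor and circle problems}, arXiv:2605.21476.

\bibitem{No} W. G. Nowak, \emph{An $\Omega$-estimate for the lattice rest of a convex planar domain}, Proc. Roy. Soc. Edinburgh Sect. A 100 (1985), 295--299.

\bibitem{So} K. Soundararajan, \emph{Omega results for the divisor and circle problems}, Int. Math. Res. Not. (2003), no. 36, 1987--1998.

\bibitem{Zy} A. Zygmund, \emph{Trigonometric Series}, Vol. I, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
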